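# The Reach and the Limits of Group Order Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dahan introduced the extension FP+ord of fixed-point logic by a group order operator, proved that it canonizes structures with Abelian colors, and left open whether it captures polynomial time (P). We extend the canonization theorem to color groups whose Sylow subgroups have bounded nilpotency class. The same proof shows that FP+ord, and even rank logic, captures P on every class of structures of bounded color class size. We then show that FP+ord does not capture P on all finite structures.

## I. Introduction

It is unknown whether some logic expresses exactly the polynomial-time properties of finite structures [13]. Fixed-point logic with counting (FPC) does not [6]. Its extension FP+rk by a rank operator [10] was ruled out by Lichter [14], and a recent preprint rules out Choiceless Polynomial Time (CPT) [17]. Dahan [8] proposed a further candidate, FP+ord, which can compute the order of a permutation group with definable generators. He proved that it canonizes structures with Abelian colors. Lichter's structures are of this kind, so FP+rk < FP+ord.

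The usual test for a candidate is the class of structures whose color classes have bounded size. These have long been canonizable in polynomial time [3], but the algorithm chooses coset representatives. CPT handles bounded Abelian [1] and dihedral [15] color classes, and rank logic handles classes of size two (see [1], [14]). As of September 2026, no candidate logic was known to handle the general case [9]. The same paper shows that the subgroups used by the algorithm need not have definable generating sets.

Our first result is that FP+ord canonizes structures whose color groups have Sylow subgroups of class at most $d$, for every fixed $d$. The case $d=1$ already contains Dahan's theorem. For color classes of bounded size, FP+rk suffices. We store a labeling coset through its projections to boundedly many colors, and recover larger projections from linear equations. A special case of this phenomenon was found by Barto, Hadek and Zhuk [4], who solve coset constraints over $D_4$ and $\mathbb Z_{p^2}$ by a bounded level of an affine hierarchy.

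Our second result is that FP+ord does not capture P, as expected in [8]. We prove that a suitable Cai–Fürer–Immerman twist over $\mathbb F_p$ changes the order of a definable group only by a power of $p$. We then use two structures whose difference can be presented as a twist over either $\mathbb F_2$ or $\mathbb F_3$.

Playing two primes against each other is an idea of Berkholz and Grohe [5]. Coupling them through the sign of a permutation is due to Gkantzounis [12], who used it against cohomological $k$-equivalence. Our recursive hiding of a twist is inspired by Lichter's blurring [14]. The second result depends on the classification of finite simple groups.

Section II fixes the definitions. Sections III and IV prove the canonization theorem, and Section V proves the separation. The longer auxiliary proofs are in the appendices.

## II. Logics and colored structures

### A. Preliminaries

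We follow the conventions of [8]. Both FP+rk and FP+ord extend FPC and have its number sort. Given $\varphi(\vec p,\vec s,\vec t)$, the operator ord considers those relations $\varphi(\vec a,\cdot,\cdot)$ that are permutations of the set of all tuples of the type of $\vec s$. It returns, in binary, the order of the group they generate. Membership in such a group is definable [8, Lemma III.3].

A logic *canonizes* a class if it defines a copy of each member on the number sort. It then captures P on that class, by the Immerman–Vardi theorem.

**Lemma II.1.** *FP+ord defines the solvability of definable linear systems over $\mathbb Z_m$, for polynomially bounded $m$. For prime $m$, so does FP+rk.*

*Proof.* Represent a column $c$ by the permutation $(e,z)\mapsto(e,z+c_e)$, where $e$ ranges over the equations and $z$ over $\mathbb Z_m$. Solvability becomes a membership test. For prime $m$, compare two ranks. ∎

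For a tuple $x$ or a set of tuples $S$, we write $x_U$ and $S_U$ for the projections to a set $U$ of coordinates. Groups act on the right unless written otherwise. A finite group has *Sylow class at most $d$* if all its Sylow subgroups have nilpotency class at most $d$.

### B. Orderings of a color class

A colored structure carries a total preorder, whose classes $A_1,\dots,A_n$ are the *color classes*. Let $A_i^<$ be the interval of numbers occupied by $A_i$ in any ordering that refines the preorder.

**Definition II.2.** A colored structure has *transitive colors* if a relation $\Phi(i,j,x,y)$, with $i,j$ numerical, lists generators of a transitive group $\Gamma_i\le\mathrm{Sym}(A_i)$ for each $i$.

Structures with Abelian colors [8] are of this form, with all $\Gamma_i$ Abelian.

**Lemma II.3.** *Suppose that the colors are transitive, or that the color classes have bounded size. Then FPC defines nonempty sets $X_i$ of bijections $A_i\to A_i^<$, indexed by tuples of bounded length, such that $X_i=G_i\circ x_i$ for some group $G_i\le\mathrm{Sym}(A_i^<)$ and some $x_i\in X_i$. In the first case, $G_i$ is isomorphic to a section of $\Gamma_i$.*

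*Proof.* For bounded classes, take all bijections.

For transitive colors, breadth-first search from $a\in A_i$ along the ordered generators defines an ordering of $A_i$. Keep the orderings under which the list of generators has the lexicographically least image. They are exactly the isomorphisms from $A_i$, with its generators, to this image. Hence $G_i$ is isomorphic to the centralizer of $\Gamma_i$ in $\mathrm{Sym}(A_i)$. This centralizer is isomorphic to $N_{\Gamma_i}(B)/B$, where $B$ is a point stabilizer. ∎

## III. Defining the projections of a coset

We show that large projections of a coset can be recovered from small ones by linear algebra.

**Definition III.1.** Let $S\subseteq\prod_iY_i$. A *pseudo-distribution on $S$ of level $k$ modulo $m$* is a family of functions $\mu_U:S_U\to\mathbb Z_m$, for $|U|\le k$, such that each has sum $1$ and $\mu_V$ is the marginal of $\mu_U$ whenever $V\subseteq U$.

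It is *pinned* to $w\in\prod_{i\in W}Y_i$ if $\mu_U(x)=0$ whenever $x$ and $w$ disagree on $U\cap W$.

The set $S$ is *$r$-determined* if it contains every $x$ such that $x_U\in S_U$ for all $|U|\le r$.

**Lemma III.2.** *A pseudo-distribution on a full product $\prod_iY_i$ consists of the marginals of an element of $\mathbb Z_m[\prod_iY_i]$.*

*Proof.* Choose $y_i\in Y_i$ and write $\mathbb Z_m[Y_i]=\mathbb Z_my_i\oplus J_i$, where $J_i$ consists of the vectors of sum zero. The tensor product of these modules has one summand $\bigotimes_{i\in V}J_i$ for each set $V$. The marginal on $U$ retains exactly the summands with $V\subseteq U$. Compatible marginals therefore prescribe each summand consistently. ∎

Fix $d\ge1$ and $b\ge2$, and let $a=(4d)^d$. For a prime $p\le b$, let $q_p$ be the largest power of $p$ that is at most $b$. The results of this section hold for each of two choices of parameters:

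- the *ring parameters* $\ell=a$ and $m_p=q_p^a$;
- the *field parameters* $\ell=ab^a$ and $m_p=p$.

**Lemma III.3.** *Let a finite $p$-group $Q$, of class at most $d$ and exponent at most $b$, act on finitely many finite sets $\Omega_e$. Let $o,o'\in\prod_e\Omega_e$, and let $u,u'\in\mathbb Z_{m_p}[Q]$ have coefficient sum $1$. If $ou$ and $o'u'$ have the same marginals on all sets of at most $\ell$ coordinates, then $o'\in oQ$.*

The proof is in Appendix A. We pass to arbitrary groups by averaging over the cosets of a Sylow subgroup, as in the classical transfer.

**Theorem III.4.** *Let $G_1,\dots,G_n$ be finite groups of Sylow class at most $d$ whose elements have order at most $b$. Let $K\le\prod_iG_i$ be $r$-determined, and put $k=r\ell+2$. For every $W$ and every $w\in\prod_{i\in W}G_i$, the following are equivalent:*

1. *$w\in K_W$.*
2. *For each prime $p\le b$, there is a pseudo-distribution on $K$ of level $k$ modulo $m_p$ that is pinned to $w$.*

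*Proof.* Point masses show that (1) implies (2). For the converse, take a counterexample with $W$ minimal, and choose $j\in W$.

The tuples satisfying (2) form a group, because pseudo-distributions can be convolved. By minimality, we may multiply $w$ by an element of $K_W$ so that $w_i=1$ for $i\ne j$. Replacing $w$ by a suitable power, we may assume that its order is a power of a prime $p$.

Let $\mu$ be the pseudo-distribution for $p$. Push each $\mu_U$ forward along the map that takes an element to its $p$-part. This preserves compatibility and pinning, so we may assume that $\mu$ is supported on $p$-elements.

Since $w_j\in K_j$, some Sylow $p$-subgroup $P$ of $K$ has $w_j\in P_j$. Put
$$\hat P=\prod_iP_i,\qquad L=\{g\in K:g_W=1\}.$$

*Claim: for $|U|\le k-2$, the support of $\mu_U$ lies in $(PL)_U$.*

It suffices to treat sets $U\ni j$ of size at most $k-1$. Let $K^i$ be the kernel of the projection of $K$ to coordinate $i$, and let
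$$L'=\bigcap_{i\in W\setminus\{j\}}K^i,\qquad D=\bigcap_{i\in W\setminus\{j\}}(K^i)_U.$$
Empty intersections are read as $K$ and $K_U$. An element $g$ in the support of $\mu_U$ extends to the support of each $\mu_{U\cup\{i\}}$, so $g\in D$.

The iterated commutator of the groups $K^i$ above lies in $L'$. Hence $D/L'_U$ is a nilpotent normal subgroup of $K_U/L'_U$, and its $p$-elements lie in every Sylow $p$-subgroup. Thus $g$ lifts to some $\tilde g\in PL'$.

Since $g_j=w_j\in P_j$, we have $\tilde g_W\in K_W\cap\hat P_W$. This intersection is a $p$-group containing the Sylow subgroup $P_W$ of $K_W$, so it equals $P_W$. Therefore $\tilde g\in PL$, which proves the claim.

Choose representatives in $L$ for $P\backslash PL$. Their number is prime to $p$, so the uniform distribution $\nu$ on them is defined modulo $m_p$. It is pinned to $1$ on $W$, while $\nu*\mu$ is pinned to $w$. By the claim, both induce the uniform distribution on $P_U\backslash(PL)_U$ for $|U|\le r\ell$.

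Choose maps $\pi_i:K_i\to P_i$ with $\pi_i(1)=1$ and $\pi_i(hg)=h\pi_i(g)$ for $h\in P_i$. Let $Q=\{z\in\hat P:z_W=1\}$, and extend $w$ by identities outside $W$. Applying the $\pi_i$ to $\nu$ and $\nu*\mu$ gives pseudo-distributions on the full products $Q$ and $wQ$. By Lemma III.2, they are the marginals of $u$ and $wu'$ for some $u,u'\in\mathbb Z_{m_p}[Q]$.

For $|E|\le r$, let $\Omega_E=P_E\backslash\hat P_E$, and let $o$ be the tuple of trivial cosets. The coset $P_E\pi(g_E)$ depends only on $P_Eg_E$. Hence $ou$ and $(ow)u'$ have the same marginals on any $\ell$ of the $\Omega_E$.

By Lemma III.3, some $z\in wQ$ fixes $o$. This means that $z_E\in P_E\le K_E$ for all $|E|\le r$. Since $K$ is $r$-determined, $z\in K$. Thus $w=z_W\in K_W$, a contradiction. ∎

## IV. Canonizing structures with non-Abelian colors

**Theorem IV.1.** *Fix $d$ and $b$.*

1. *FP+ord canonizes structures with transitive colors of Sylow class at most $d$.*
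2. *FP+rk canonizes those among them whose color groups have exponent at most $b$.*
3. *FP+rk canonizes all structures with color classes of size at most $b$.*

**Corollary IV.2.** *FP+rk and FP+ord capture P on every class of structures of bounded color class size.*

The exponent bound in (2) cannot be dropped, even for Abelian colors [14], [8].

*Proof of Theorem IV.1.* Take $X_i$ and $G_i$ from Lemma II.3, and let $r$ bound the arities in the signature. In case (1), use the ring parameters, with $\max(2,\max_i|X_i|)$ as the bound on element orders. In the other cases, the element orders and the Sylow class are bounded, and we use the field parameters. In all cases, $k$ is constant and the moduli are polynomially bounded.

We follow the refinement scheme of [3], [1], [8]. List the sets of at most $r$ colors as $E_1,E_2,\dots$. The *code* of $x\in\prod_{i\in E}X_i$ is the image under $x$ of the substructure on $\bigcup_{i\in E}A_i$. Let $S^0=\prod_iX_i$. Let $S^t$ consist of the $x\in S^{t-1}$ for which $x_{E_t}$ has the least code.

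Each $S^t$ is nonempty and $r$-determined. It has the form $K^t\circ x$, where $K^0=\prod_iG_i$ and $K^t$ is the stabilizer of the least code in $K^{t-1}$. Theorem III.4 therefore applies to $S^t$ through the coordinatewise bijection $g\mapsto g\circ x$. The resulting linear systems refer only to the projections of $S^t$, and not to $x$.

We define the relations $S^t_U$, for $|U|\le k$, by induction on $t$. Given them for $t-1$, the existence of a pinned pseudo-distribution is a definable linear system. By Lemma II.1 and Theorem III.4, we can define $S^{t-1}_{U\cup E_t}$. From these relations, FPC defines the least code and the relations $S^t_U$.

Keeping $t$ as an extra argument makes this an inflationary fixed point of bounded arity. The union of the least codes is the image of the structure under any member of the final coset. ∎

## V. Separation of group order logic from polynomial time

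**Theorem V.1.** *FP+ord does not capture P.*

We first state the effect of a twist on a definable group, then deduce Theorem V.1, and finally prove the statement about twists.

### A. Clouds

Fix a prime $p$, finite sets $I\subseteq I'$, and an integer $N$. These data define a *cloud*, as follows.

A *row* at the *location* $v\in I$ is a pair $(v,x)$ with $x\in\mathbb F_p^{I'}$. Each row has $N$ numbered copies, called *tokens*, which are *twins* of one another. A *twin permutation* permutes the copies of each row.

A *charge* is a vector $s\in\mathbb F_p^I$. The set $T_s$ contains the tokens of the rows $(v,x)$ with $\sum_wx_w=s_v$.

A *flow* is an antisymmetric matrix $y\in\mathbb F_p^{I\times I}$ with zero diagonal. It adds $y_{vw}$ to coordinate $w$ of each row at $v$. It thus maps $T_s$ onto $T_{s+\partial y}$, where $(\partial y)_v=\sum_wy_{vw}$. A flow with $\partial y=0$ is a *circulation*.

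We consider tuples whose entries are tokens from a common $T_s$, or labels from a finite set on which all these maps act trivially. A set $\Omega$ of tuples is *uniform* if it is closed under flows and twin permutations. Its part over $T_s$ is written $\Omega_s$.

**Lemma V.2.** *Suppose that $|I|$ is large compared with the lengths of the tuples involved.*

1. *A relation over $T_s$ invariant under circulations and twin permutations extends uniquely to a uniform relation.*
2. *Boolean operations, counting quantifiers and transitive closure, evaluated over each $T_s$, turn uniform relations into uniform relations.*

*Proof.* (1) Every short tuple can be moved into $T_s$ by a flow. If $y$ maps one tuple over $T_s$ to another, then $\partial y$ vanishes at their locations. Subtracting a flow on the remaining locations makes $y$ a circulation.

(2) Let $\vec a$ lie over both $T_s$ and $T_{s'}$, and suppose $s_v\ne s'_v$. A flow on one edge from $v$ to another location outside $\vec a$ fixes $\vec a$, and matches the tokens of $T_s$ at $v$ with those of $T_{s'}$. This handles counting. Transitive closure follows stage by stage. ∎

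A *system of width $c$* consists of a uniform set $\Omega$ of $c$-tuples with $|\Omega_s|\le N^c$, and a uniform relation that assigns to each $c$-tuple $\pi$ over $T_s$ a permutation $g_\pi$ of $\Omega_s$. Let $H_s$ be the group generated by these permutations.

**Theorem V.3.** *Let $|I|$ be sufficiently large in terms of $p,c$, and let $N$ be sufficiently large in terms of $p,c,|I'|$. For every system of width $c$ and all charges $s,s'$, the ratio $|H_s|/|H_{s'}|$ lies in $p^{\mathbb Z}$.*

### B. Coupling two primes

Let $D=\{1,\dots,2n\}$. We adapt from [12] two linear systems with $0/1$ coefficients on which $\mathrm{Sym}(D)$ acts. Write $M_p$ for the matrix and $\beta_p$ for the right-hand side.

- Over $\mathbb F_3$, the equations are the $n$-subsets of $D$. The unknowns are the $(n+1)$-subsets, and each occurs in the equations it contains. The vector $\beta_3$ lists the coefficients of $\prod_{i=1}^n(z_{2i-1}-z_{2i})$.
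- Over $\mathbb F_2$, the equations are the ordered pairs $(i,j)$ with $i\ne j$. The unknowns are the sets $\{e,f\}$ of two $2$-subsets sharing one point. Such an unknown occurs in $(i,j)$ if $\{i,j\}\in\{e,f\}$. We set $\beta_2(i,j)=1$ exactly when $i<j$.

In both cases,
$$\beta_p^g-\beta_p\in\mathrm{im}\,M_p\iff g\text{ is even}.\tag{1}$$

For $p=2$, the image consists of the symmetric vectors supported on an even number of unordered pairs, and $\beta_2^g-\beta_2$ marks inversions.

For $p=3$, we recall the argument of [12]. The vector $\beta_3$ is orthogonal to the image, while $\langle\beta_3,\beta_3\rangle=2^n\ne0$. So it is not in the image. A transposition inside a factor negates it. A transposition between factors negates it modulo the image, because $M_3$ acts as $\sum_i\partial/\partial z_i$ and
$$(a-b)(c-d)+(a-c)(b-d)=-M_3(abc+abd+acd+bcd).$$

Replace each unknown by $L$ numbered copies. For each equation $E$, build a cloud on the set $I_E$ of copies occurring in $E$, with $I=I'=I_E$. Write its locations as $(E,v)$.

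Given charges $s$ for all clouds, the structure $\mathfrak C_s$ consists of $D$, the locations, and the tokens. Its relations record:

- for each location, its prime and the subset or ordered pair indexing its equation;
- which locations have the same unknown, and the order of their copy numbers;
- the location of each token;
- the value $x_w-x'_w$, for tokens $x,x'$ at $(E,v)$ and a location $(E,w)$;
- the value $x_w+x'_v$, for tokens at $(E,v)$ and $(E,w)$ with $v\ne w$;
- the value $x_v-x'_v$, for tokens at $(E,v)$ and $(E',v)$.

This requires only a fixed finite signature.

A *gauge map* applies a flow in each cloud and adds a value $h_v$, independent of $E$, to coordinate $v$ of the rows at $(E,v)$. Let $\mathcal G$ be generated by gauge maps, twin permutations and $\mathrm{Sym}(D)$.

The isomorphisms between the $\mathfrak C_s$ are exactly the maps induced by $\mathcal G$. Indeed, an isomorphism fixing $D$ fixes the locations. The fourth kind of relation forces it to translate the rows at each location, and the last two force these translations to form a gauge map.

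Let $\bar s_p$ list the total charges of the clouds over $\mathbb F_p$. Modulo $\mathrm{im}\,M_p$, it is unchanged by gauge maps. Give it the sign $+$ if it is congruent to $\beta_p$, and $-$ if it is congruent to $\beta_p^g$ for odd $g$. Call $s$ *signed* if both signs exist. By (1), even permutations preserve the signs and odd permutations reverse both. Their product is therefore an isomorphism invariant.

*Proof of Theorem V.1.* Let $\mathcal Q$ be the isomorphism closure of the structures $\mathfrak C_s$ with signs $(+,+)$ and $N\ge t!$, where $t$ is the size of the same structure for $N=1$. This class is in P. One checks that the input arises from its quotient by the twin relation, with the required multiplicity, and then tests the quotient by brute force.

Consider an FP+ord sentence with $k$ variables. Take $L=k+1$, then $n$ large, then $N$ large. We need two facts about tuples $\vec a$ of length at most $k$.

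*(i) If $\vec a$ lies in two signed structures with the same signs, a gauge map between them fixes $\vec a$.* Correct the total charges using a copy number absent from $\vec a$. Then correct the individual charges by flows avoiding its locations.

*(ii) Some transposition of $D$ fixes $\vec a$.* We use the pigeonhole argument of [12]. For each entry, set aside at most three indices: the entry itself if it lies in $D$, the index added to a ternary equation by the unknown of its location, or the three indices of a binary unknown. For every other index $l$, record whether it belongs to the equation and, for a token, the values on the at most $2L$ copies associated with $l$. There are at most $4^{Lk}$ joint records. Two indices have the same record, and their transposition fixes $\vec a$.

We show by induction that the value of each subformula at $\vec a$ is the same in all signed structures containing $\vec a$. Equivalently, the subformula defines in all of them the trace of one $\mathcal G$-invariant relation. Relation variables range over such relations during the induction.

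Atoms and Boolean operations are immediate. Quantifiers and counting are handled as in Lemma V.2, and fixed points stage by stage.

Consider an application of ord with parameters $\vec a$. Every short tuple of any $\mathfrak C_s$ belongs to some signed structure. The invariant relation for the inner formula therefore defines generators in every $\mathfrak C_s$ containing $\vec a$, signed or not. Replace relations that are not permutations by the identity.

Vary the charge in one cloud, away from $\vec a$. Remove the locations of $\vec a$ from its set $I$, and treat all elements other than the tokens located in $I$ as labels. This gives a system of width $k+1$. By Theorem V.3, changing the charges over $\mathbb F_p$, one cloud at a time, changes the group order by a power of $p$.

By (i), the order in a signed structure depends only on the signs. Denote it by $o(\pm,\pm)$, with the binary sign first. By (ii),
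$$o(+,+)=o(-,-),\qquad o(-,+)=o(+,-).$$
Thus
$$\frac{o(-,+)}{o(+,+)}=\frac{o(+,-)}{o(+,+)}\in2^{\mathbb Z}\cap3^{\mathbb Z}=\{1\}.$$
This completes the induction.

The sentence takes the same value for signs $(+,+)$ and $(-,+)$, so it does not define $\mathcal Q$. ∎

### C. Hiding a twist

We now prove Theorem V.3. Arrange $I$ on a cycle, and write $U^r$ for the set of locations within distance $r$ of $U$. From now on, *bounded* means bounded in terms of $p$ and $c$.

We may assume that $H_s$ contains the twin permutations. To arrange this, add a copy of $T_s$ to $\Omega_s$, let the old generators fix it, and add the twin transpositions as generators. The new group is a semidirect product. Its order is the old order times a factor independent of $s$, and the width remains bounded.

A generator can exchange tokens in a tuple with its own parameters. A long product can therefore carry one tuple through the whole cloud. The following proposition, proved in Appendices B and C, removes this difficulty.

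**Proposition V.4.** *There is a uniform assignment of a bounded set $\mathrm{loc}(\omega)\subseteq I$ to each $\omega\in\Omega$, containing the locations of its tokens. There are also a bounded $r$ and subgroups $S_s\le H_s$, which preserve $\mathrm{loc}$ and are carried to one another by flows, such that:*

1. *The index $|H_s:S_s|$ is independent of $s$.*
2. *Every element of any $S_{s_0}$ belongs to a family $(h_s\in S_s)_s$ in which $\omega h_s$ depends only on $\omega$ and the restriction of $s$ to $\mathrm{loc}(\omega)^r$.*

Write $e_v$ for the unit charge at $v$.

**Lemma V.5.** *For each $n$, there are a finite set $R$, a root $v\in R$, and a group word $w$ in the flows on $R$, with exponent sum a power of $p$, that have the following property.*

*Let $T\subseteq R$ with $|T|\le n$. Let $\Phi$ map flows to a group. Suppose that $\Phi(y)$ depends only on the entries $y_{tu}$ with $t\in T$, and that $\Phi(y)=1$ whenever $e_v+\partial y$ vanishes on $T$. Then $w$ evaluates to $1$ under $\Phi$.*

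*Proof.* For $n=0$, take one location and the one-letter word $[0]$.

For the step, take disjoint copies $(R_b,v_b,w_b)$, $0\le b\le p$, of the construction for $n$, each with exponent sum $q$. Add a new root $v$.

Let $E\subseteq\{0,\dots,p\}$ with $|E|\equiv1\pmod p$. Let $y_E$ move one unit along the edge from $v$ to $v_b$ for each $b\in E$, so that $e_v+\partial y_E=\sum_{b\in E}e_{v_b}$. Put $w'_b=w_b$ for $b\in E$, and $w'_b=[0]^q$ otherwise.

Start from the letter $[y_E+y_0+\dots+y_p]$, where $y_b$ ranges over the flows on $R_b$. Apply $w'_p$ in the variable $y_p$, then $w'_{p-1}$ in $y_{p-1}$, and so on. This gives a word $u_E$ of exponent sum $q^{p+1}$. Set
$$w=u_{\{0\}}\cdots u_{\{p\}}\,u_{\{0,\dots,p\}}^{-1}.$$
Its exponent sum is $pq^{p+1}$.

Let $|T|\le n+1$. Call $y_b$ *clean* if it leaves zero charge on $T\cap R_b$. Suppose $|T\cap R_b|\le n$ for all $b\in E$. After each substitution, the value is $1$ whenever all remaining variables are clean, by the induction hypothesis. Hence $u_E$ evaluates to $1$.

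This proves the assertion unless $T\subseteq R_b$ for some $b$. In that case, $u_{\{b'\}}$ evaluates to $1$ for $b'\ne b$. The words $u_{\{b\}}$ and $u_{\{0,\dots,p\}}$ have the same value, since every substitution outside $R_b$ merely takes a $q$-th power. ∎

*Proof of Theorem V.3.* List the possible values of $\mathrm{loc}$ as $V_1,V_2,\dots$. The $i$-th *cell* consists of the tuples with value $V_i$. Let $D^i_s$ be the group induced on it by the elements of $S_s$ that fix all earlier cells pointwise. Then $|S_s|=\prod_i|D^i_s|$. By applying flows, we see that $|D^i_s|$ depends only on the total charge.

Fix $i$ and $s$. Apply Lemma V.5 with $n=\max_j|V_j^r|$, and place $R$ in $I\setminus V_i^r$. Let $\eta\in D^i_s$ be induced by an element fixing the earlier cells, and extend that element by Proposition V.4. Put
$$\Phi(y)=y\,h_{s+e_v+\partial y}\,y^{-1}\in S_{s+e_v}.$$

On an earlier cell $j$, this map satisfies Lemma V.5 with $T=R\cap V_j^r$. On cell $i$, it is constantly $\eta$. Evaluating $w$ shows that $\eta^{q}\in D^i_{s+e_v}$ for some power $q$ of $p$.

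Thus $D^i_{s+e_v}$ contains all elements of $D^i_s$ of order prime to $p$. These generate a subgroup of $p$-power index in $D^i_s$. The part of $|D^i_s|$ prime to $p$ therefore divides that of $|D^i_{s+e_v}|$. After $p$ steps the charge returns to $s$, so these parts are all equal. Proposition V.4(1) completes the proof. ∎

## VI. Conclusion

Commutativity in Dahan's canonization theorem can be replaced by a bound on the Sylow class, and rank logic already captures P on structures of bounded color class size. On arbitrary structures, FP+ord does not capture P.

One case between these results remains open: transitive colors with no bound on the Sylow class. Our separating structures do not settle it, because their index set $D$ carries no ordered generators. Lemma III.3 is the only step of the canonization proof that needs the bound.

## Appendix A. Proof of Lemma III.3

The ring $\mathbb Z_{m_p}[Q]$ is local, so $u'$ is a unit. Multiplying by its inverse, we may assume $u'=1$. The one-coordinate marginals give $o'_e\in o_eQ$, so we may also assume $\Omega_e=o_eQ$.

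An *$\ell$-local sum* is a sum of functions that each depend on at most $\ell$ coordinates. Every such sum modulo $m_p$ that vanishes on $oQ$ also vanishes at $o'$. Assuming $o'\notin oQ$, we construct one that does not.

Write $q=q_p$. Let $F$ be a finitely generated free nilpotent group of class $d$ mapping onto $Q$. We use the Magnus embedding [16, Ch. 5] of $F$ into the ring of integer noncommutative polynomials truncated above degree $d$. An element of $\gamma_jF$ is $1$ plus terms of degree at least $j$. Its degree-$j$ part identifies $\gamma_jF/\gamma_{j+1}F$ with a direct summand $L_j$ of the homogeneous polynomials of degree $j$.

Let $F_e\le F$ be the stabilizer of $o_e$. For each $\omega_e\in\Omega_e$, fix $\sigma_e(\omega_e)\in F$ carrying $o_e$ to $\omega_e$. The group $B=F\times\prod_eF_e$ acts on $\prod_eF$ by
$$(f,h)\cdot\sigma=(h_e\sigma_ef^{-1})_e.$$
Then $\omega\in oQ$ if and only if $\sigma(\omega)\in B\cdot1$.

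Let $B_j=\{g\in B:g\cdot1\in\prod_e\gamma_jF\}$. Taking the degree-$j$ part of $g\cdot1$ is a homomorphism $B_j\to\prod_eL_j$. Its image contains $q\prod_eL_j$, because each $F_e$ contains all $q$-th powers.

Choose a basis of the image and preimages $g_1,\dots,g_t$. The coordinate functions of this basis extend to linear forms on the degree-$j$ polynomials, with coefficients in $q^{-1}\mathbb Z$.

We sift $\sigma=\sigma(\omega)$ in rounds $j=1,\dots,d$. In round $j$, compute the coordinates $c_i$ of its degree-$j$ part and replace $\sigma$ by
$$g_1^{-c_1}\cdots g_t^{-c_t}\cdot\sigma.$$
Rational powers are defined by the binomial series.

As long as the coordinates are integers, $\sigma$ stays in its $B$-orbit, and after round $j$ it lies in $\prod_e\gamma_{j+1}F$. Consequently, all coordinates in all rounds are integers exactly when $\omega\in oQ$. The first nonintegral coordinate for $o'$ lies in $q^{-1}\mathbb Z\setminus\mathbb Z$.

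All these quantities are polynomials in the coefficients of the initial $\sigma_e$. Say that a polynomial has *weight at most $w$* if its degree is at most $w$ and multiplication by $q^w$ makes its coefficients $p$-integral.

Suppose that the current coefficients have weight at most $w$. Then $c_i$ has weight at most $w+1$, and $\binom{\pm c_i}{n}$ has weight at most $n(w+2)$. In each term that survives truncation, the lower indices of the binomials sum to at most $d$. The new weight is therefore at most $w+d(w+2)\le4dw$. All coordinates thus have weight at most $a$.

Clear denominators in the first coordinate that fails for $o'$. This gives an integer $a$-local sum $f$ that is divisible by $q^a$ on $oQ$ but not at $o'$. It proves the lemma for the ring parameters.

For the field parameters, use
$$\binom{f-1}{q^a-1}-1\pmod p.$$
By Lucas's theorem, this vanishes exactly when $q^a$ divides $f$. By Vandermonde's identity, it is an $aq^a$-local sum. ∎

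## Appendix B. Proof of Proposition V.4(1)

We describe how $H_s$ can move tokens. The elements of $\Omega_s$ are called *points*.

If an object is fixed by all twin permutations fixing some bounded set of tokens, there is a least such set, since $N$ is large. We denote it by $\mathrm{tok}$. A generator $g_\pi$ commutes with the twin permutations fixing $\pi$, so it preserves $\mathrm{tok}$ outside $\pi$.

**Lemma B.1.** *Let $Y$ be a subset of an $H_s$-set. Suppose that all translates $Yh$, and all their members, have bounded $\mathrm{tok}$. For $V\subseteq I$, the number of members whose tokens are located in $V$ is the same for every translate whose own $\mathrm{tok}$ is located in $V$.*

*Proof.* Take a bounded set $T\supseteq\mathrm{tok}(Y)$, containing $t_\alpha$ copies of each row $\alpha$. Let $y_d$ count the members whose tokens outside $T$ form a prescribed set with $d_\alpha$ copies of $\alpha$. By symmetry, the choice of that set is irrelevant. The polynomial
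$$\sum_d y_d\prod_\alpha\binom{n_\alpha-t_\alpha}{d_\alpha}$$
is unchanged when $T$ grows, by Pascal's rule. Taking $T$ to contain $\pi$ shows that $g_\pi$ preserves it. Now take $T=\mathrm{tok}(Y)$, and evaluate at $n_\alpha=N$ for rows located in $V$ and $n_\alpha=0$ elsewhere. ∎

We use four known facts. An *atom* of a finite group is a perfect subnormal subgroup with a unique maximal normal subgroup. The corresponding simple quotient is its *head*.

- **(G1)** [18] Atoms correspond bijectively to the non-Abelian factors $G_i/G_{i+1}$ of any composition series. The atom $M$ of a factor satisfies $M\trianglelefteq G_i$ and $MG_{i+1}=G_i$.
- **(G2)** [11, Thm. 5.2A] For fixed $t$ and large $|R|$, a subgroup of $\mathrm{Alt}(R)$ of index less than $\binom{|R|}{t}$ lies between $\mathrm{Alt}(R\setminus T)$ and the setwise stabilizer of $T$, for a unique $T$ with $|T|<t$.
- **(G3)** (Unaffected Stabilizers Theorem [2].) Let $G$ have degree $n$. Let $\varphi:G\to\mathrm{Sym}(R)$ have image containing $\mathrm{Alt}(R)$, where $|R|>\max(8,2+\log_2n)$. Call $\omega$ unaffected if $\varphi(G_\omega)\ge\mathrm{Alt}(R)$. Then the pointwise stabilizer of all unaffected elements has image containing $\mathrm{Alt}(R)$.
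- **(G4)** [7] A finite $6$-transitive group contains the alternating group. A non-alternating simple permutation group of degree at most $n$ has order $n^{O(\log n)}$.

Composition factors of a group of degree $n$ have faithful actions of degree at most $n$. Hence, in degree $N^{O(1)}$, only an alternating composition factor can have an alternating section of degree at least $N/2$. Call such alternating groups *large*.

**Lemma B.2.** *Each $H_s$ acts on a set of* slots, *partitioned invariantly into* racks *of size at least $N/2$. To each point, slot or rack $\omega$ is equivariantly assigned a bounded set $\mathrm{sl}(\omega)$ of slots. These satisfy:*

- *(a) For $x$ in a rack $R$, we have $\mathrm{sl}(x)=\mathrm{sl}(R)\sqcup\{x\}$. If $x\in\mathrm{sl}(\omega)$, then $\mathrm{sl}(x)\subseteq\mathrm{sl}(\omega)$.*
- *(b) Let $F$ consist of five slots in one rack. Every even permutation of $F$ is induced by an element that is* pure for $F$, *meaning that it fixes every point or slot $\omega$ with $\mathrm{sl}(\omega)\cap F=\emptyset$.*
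- *(c) $\mathrm{tok}(\omega)=\bigcup_{x\in\mathrm{sl}(\omega)}\mathrm{tok}(x)$.*
- *(d) Slots are equivalence classes of pairs of points, called their* names. *In terms of names, all this structure is uniform.*

*Proof.* We first work with $H=H_0$. For each atom $M$ with large alternating head, take the natural permutation domain of the head as a rack $R_M$. This construction is canonical, so circulations also act on slots.

Let $\omega$ belong to an $H$-set of size $N^{O(1)}$. Applying (G2) to the image of $M_\omega$ gives a bounded set $T_M(\omega)\subseteq R_M$. Put $\mathrm{sl}(\omega)=\bigcup_MT_M(\omega)$. By (G3), $T_M(\omega)$ is empty only if $M$ fixes $\omega$, since no proper normal subgroup of $M$ covers its head.

Fix a composition series $(G_i)$ of $H$. In the factor belonging to $M$, the image of $G_i\cap H_\omega$ contains the image of $M_\omega$ and stabilizes $T_M(\omega)$. The indices of these images, over all factors, multiply to $|H:H_\omega|$. Thus $\mathrm{sl}(\omega)$ is bounded. Every slot belongs to the set of some point, so there are $N^{O(1)}$ slots and racks, and the definition applies to them too.

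(a) For $x\in R_M$, the factor belonging to $M$ accounts for the entire index $|H_{R_M}:H_x|$. The two stabilizers therefore have the same images in all other factors, which gives the first assertion.

If $x\in\mathrm{sl}(\omega)$, then $H_\omega\cap H_x$ has bounded index in $H_\omega$. Its intersection with each $M$ still induces $\mathrm{Alt}(R_M\setminus T_M(\omega))$. Hence $T_M(x)\subseteq T_M(\omega)$.

(b) By construction,
$$H_\omega\cap H_R\text{ is $6$-transitive on }R\setminus\mathrm{sl}(\omega)\text{ for all $\omega$ and racks }R.\tag{2}$$
We derive (b) from (a) and (2) alone.

Choose sets $F_1,\dots,F_t\subseteq R$ of size $\lceil\sqrt N\rceil$ that meet pairwise in $F$, with $t$ bounded but larger than every $|\mathrm{sl}(\omega)|$. Let $P_i$ consist of the elements that fix $F_i\setminus F$ pointwise and fix every point or slot whose set $\mathrm{sl}$ avoids $F_i$.

By (2), (G4) and (G3), applied to the stabilizer of $F_i$, the group $P_i$ induces at least $\mathrm{Alt}(F)$. The $P_i$ normalize one another. Since $\mathrm{Alt}(F)$ is perfect, their iterated commutator, and hence their intersection, also induces it. This intersection is pure for $F$.

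*Names.* Say that $(\omega,\omega')$ names $x$ if $x$ is the unique slot in $\mathrm{sl}(\omega)\setminus\mathrm{sl}(\omega')$ minimizing $|\mathrm{sl}(x)|$. Every slot $x$ has a name. Take a point $\omega$ with $x\in\mathrm{sl}(\omega)$, and obtain $\omega'$ by moving $x$ with an element pure for a set $F$ such that $F\cap\mathrm{sl}(\omega)=\{x\}$. In particular, slots and racks have bounded $\mathrm{tok}$.

(c) A slot in $\mathrm{sl}(\omega)$ has a bounded orbit under the twin permutations fixing $\mathrm{tok}(\omega)$. So its tokens lie in $\mathrm{tok}(\omega)$.

Suppose that some token of $\omega$ belongs to none of its slots. Let $H'$ be the pointwise stabilizer of $\mathrm{sl}(\omega)$. Twin permutations in $H'$ induce a large alternating group on $\omega H'$. Some atom of $H'$ with large alternating head therefore moves an element $\omega'$ of this orbit. As above, $H'_{\omega'}$ fails to cover the corresponding factor of any composition series of $H'$.

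Take a series refining $(H'\cap G_i)$. Its large factors arise only inside the factors $\mathrm{Alt}(R_M)$ of $H$. There, $H'\cap G_i$ induces a subgroup of $\mathrm{Alt}(R_M\setminus T_M(\omega))$. But $H'_{\omega'}\cap G_i$ induces this whole group, because $H'_{\omega'}$ has bounded index in $H_{\omega'}$. This is a contradiction.

(d) Extend the relations on names to all charges by Lemma V.2(1). Equivariance, the size bounds, (a), (c) and (2) are expressible with boundedly many variables, using counting and transitive closure. Here the tokens of a slot are those common to all its names, and similarly for racks. These properties therefore hold for every charge, and (b) follows from them. ∎

**Locations.** Consider the orbits on slots of the group generated by $H_0$ and the circulations. In each orbit, choose one name of one slot. Let $Z(x)$ be the set of locations in that name, for every $x$ in the orbit. Extend $Z$ uniformly to all charges. It is invariant under $H_s$ and constant on each rack.

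For a point or slot $\omega$, let $\mathrm{loc}(\omega)$ consist of the locations of $\mathrm{tok}(\omega)$ together with all $Z(x)$ for $x\in\mathrm{sl}(\omega)$. Then
$$\mathrm{loc}(\omega)=\bigcup_{x\in\mathrm{sl}(\omega)}\mathrm{loc}(x).\tag{3}$$
For a rack, put $\mathrm{loc}(R)=Z(R)\cup\bigcup_{x\in\mathrm{sl}(R)}\mathrm{loc}(x)$. An object is *located in* $V$ if its $\mathrm{loc}$ is contained in $V$.

By Lemma B.1, each slot $x$ has a name whose tokens are located in $\mathrm{loc}(x)$. Using such names, we identify $x$ across all charges that agree on $\mathrm{loc}(x)$.

**Colorings.** For $U\subseteq I$, put $\lambda_U(\omega)=\mathrm{loc}(\omega)\cup U$, and view $\lambda_U$ as a coloring of the slots.

By Lemma B.1, all racks in the orbit of $R$ that are located in $V$ have the same number $n_R(V)$ of slots located in $V$. By Lemma V.2, this number is a uniform function of $R$. For an $H_s$-translate $\lambda$ of $\lambda_U$, put
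$$\lambda(R)=U\cup Z(R)\cup\bigcup_{x\in\mathrm{sl}(R)}\lambda(x).$$
Every color on $R$ contains $\lambda(R)$, and
$$|\{x\in R:\lambda(x)\subseteq V\}|=n_R(V)\qquad\text{for }V\supseteq\lambda(R).\tag{4}$$

Thus the colors on $\mathrm{sl}(R)$ determine the number of slots of each color in $R$. Conversely, every rearrangement of the colors on $R$ is achieved by a product of pure elements, and we may keep boundedly many unchanged slots fixed. Parity is no obstacle, since $N$ is large and two of the remaining slots have the same color.

*Proof of Proposition V.4(1).* Let $S_s$ be the stabilizer of $\lambda_\emptyset$. By (3), it preserves $\mathrm{loc}$ on points.

Stabilize the coloring in order of increasing $|\mathrm{sl}(x)|$. By the preceding paragraph, the index at each step is the product, over the racks concerned, of their numbers of color rearrangements. These multinomial coefficients, and the number of racks having each of them, are independent of $s$ by Lemma V.2(2). ∎

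## Appendix C. Proof of Proposition V.4(2)

An *item* is a point or a slot. A set $\Sigma$ of slots is *closed* if it contains $\mathrm{sl}(x)$ for each of its members. The *depth* of an item over $\Sigma$ is $|\mathrm{sl}(\omega)\setminus\Sigma|$.

The slots of a rack $R$ outside $\Sigma$ have a common depth, which exceeds the depths in $\mathrm{sl}(R)$. An element pure for a set $F$ of depth $i$ fixes all other slots of depth at most $i$.

Fix any base charge, and write charges as differences from it. A *family over $U$ of radius $r$* assigns an element $h_s\in H_s$ to every $s$ vanishing on $U^r$. For $\Sigma$ located in $U$, the family is *$(\Sigma,\rho)$-local* if, for all items $\omega$ of depth at most $\rho$:

- $\lambda_U(\omega h_s)=\lambda_U(\omega)$;
- $\omega h_s$ depends only on $\omega$ and the restriction of $s$ to $\mathrm{loc}(\omega)^r$.

The action on $\Sigma$ is then independent of $s$. Each generator gives a local family over the locations of its parameters. Local families can be inverted, and they can be composed over the union of their sets when their sets $\Sigma$ correspond.

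**Lemma C.1.** *For all $\rho,k$, there is an $r$, depending only on $\rho,k,c$, such that the following holds for every base charge, provided that $|I|$ and then $N$ are large enough.*

*Let $\Sigma$ be closed and located in $U$, with $|\Sigma|,|U|\le k$. Suppose that $h\in H_0$ stabilizes $\Sigma$ and preserves $\lambda_U$ on items of depth at most $\rho$. Then $h=h_0$ for a $(\Sigma,\rho)$-local family over $U$ of radius $r$.*

Proposition V.4(2) is the case $\Sigma=U=\emptyset$, with $\rho$ bounding all $|\mathrm{sl}(\omega)|$.

*Proof.* We use induction on $\rho$, for all $k$ simultaneously. Bounds may now depend on $\rho$ and $k$. The radius is increased only boundedly many times.

**Step 1: pure families.** Let $\Sigma$ be any bounded closed set. Let $F$ be five slots of one rack, of depth between $1$ and $\rho$. Let $W$ be a bounded set in which $\Sigma$ and $F$ are located. We claim that every even permutation of $F$ is induced by a $(\Sigma,\rho)$-local family over $W$ whose members are all pure for $F$. For $\rho=0$, there is nothing to prove.

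For each charge $s$ vanishing on $W$, the permutation has a pure lift preserving $\lambda_W$. Indeed, start with any pure lift. It changes the coloring only on racks $R$ with $\mathrm{sl}(R)\cap F\ne\emptyset$. Correct these racks in order of depth, using (4). The corrections fix $F$ and are pure for $F$.

Let $\Sigma^+$ be the closure of $\Sigma\cup F$. By induction, with base $s$, this lift extends to a $(\Sigma^+,\rho-1)$-local family over $W$.

Consider the group of all such local families stabilizing $\Sigma^+$ and $F$. For each $s$, those that are pure at $s$ form a normal subgroup inducing at least $\mathrm{Alt}(F)$. Since $\mathrm{Alt}(F)$ is perfect, so does the intersection of these subgroups.

A family in this intersection is $(\Sigma,\rho)$-local. Any item of depth at most $\rho$ over $\Sigma$ that it moves has depth at most $\rho-1$ over $\Sigma^+$.

From now on, colorings and equalities of group elements concern only items of depth at most $\rho$.

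**Step 2: sorting.** Let $\Sigma'$ be a bounded closed set located in a bounded set $W\supseteq U$. A coloring is *$(\Sigma',W)$-admissible* if:

- it is a translate of $\lambda_U$;
- it gives color $U$ to every slot of $\Sigma'$;
- $\lambda(x)\cup W=\lambda_W(x)$ for every slot $x$ under consideration.

Let $s$ vanish on $W^r$, and let $\lambda,\lambda'$ be admissible. We construct an element of $H_s$ that fixes $\Sigma'$, preserves $\lambda_W$, and carries $\lambda$ to $\lambda'$.

Proceed by increasing depth over $\Sigma'$. Split each rack $R$ of the current depth into classes
$$C=\{x\in R:\lambda_W(x)=V\}.$$
By (4), the current coloring and $\lambda'$ have the same color counts on $C$.

Suppose $|C|<N/2$. Translate either coloring back to $\lambda_U$. The image of $C$ is invariant under the twin permutations fixing the tokens of its rack, so its slots have no further tokens. Both colorings are therefore constantly $\lambda(R)$ on $C$, and nothing has to be done.

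Otherwise, choose an even permutation of $C\setminus\Sigma'$ matching the colorings. Write it as a product of $3$-cycles, each within a five-element subset of $C\setminus\Sigma'$. Realize these by the pure families of Step 1 over $V$. As their base, take the charge equal to $s$ on $V^r$ and zero elsewhere.

These elements move only items with $\lambda_W(\omega)\supseteq V$, and so preserve $\lambda_W$. Make the choices by a fixed rule depending only on $C$, its two colorings and $s|_{V^r}$. Treat the classes in a fixed order.

By induction on the depth, the image of $\omega$ depends only on $s|_{\mathrm{loc}(\omega)^r}$ and on the two colorings of the slots located in $\lambda_W(\omega)$.

**Step 3: transporting $\Sigma$.** Let $\Sigma'$ be in the $H_0$-orbit of $\Sigma$, and let $W$ be the union of $U$ and its locations. We construct a $(\Sigma,\rho)$-local family over $W$ that carries $\Sigma$ to $\Sigma'$.

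First, for every $s$ vanishing on $W$, we choose a $(\Sigma',W)$-admissible *reference coloring*. By Lemma V.2, some element of $H_s$ carries $\Sigma$ to $\Sigma'$. Start with the corresponding translate $\lambda$ of $\lambda_U$, and treat racks by increasing depth.

When $R$ is reached, $\lambda(R)\cup W=\mathrm{loc}(R)\cup W$. By (4), the functions $\lambda(\cdot)\cup W$ and $\lambda_W$ take each value equally often on $R$. Rearrange the colors outside $\Sigma'$ to make these functions agree.

The multiset of colors assigned to each class is determined by $n_R$ and $\lambda(R)$. Distribute it by a fixed rule. On slots located in any $V\supseteq W$, the result then depends only on $s|_V$. For $\Sigma'=\Sigma$, it is $\lambda_U$.

Now choose a path $\Sigma=\Sigma_0,\dots,\Sigma_n=\Sigma'$, where $\Sigma_i=\Sigma_{i-1}g_i$ for generators $g_i$. Let $U_i$ be the union of $U$ and the locations of $\Sigma_i$. Let $W_i$ be the union of $U_{i-1}$, $U_i$ and the locations of the parameters of $g_i$. Their sizes are bounded independently of $n$.

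Let $\phi_i(v)$ be the first location at or after $v$ outside $W_i^r$. Put $\phi_0=\phi_{n+1}=\mathrm{id}$. Given $s$ vanishing on a sufficiently large bounded neighborhood of $W$, obtain $s_i$ by moving each charge $s_v$ to $\phi_i(v)$. Let $y_i$ move each $s_v$ along the edge from $\phi_i(v)$ to $\phi_{i+1}(v)$. Then $s_i$ vanishes on $W_i^r$, and $y_i$ vanishes at $U_i^r$.

Apply, in order,
$$y_0,\ g_1,\ y_1,\ \dots,\ g_n,\ y_n.$$
After each operation, use Step 2 to restore the reference coloring. Sort over $U_i$ after $y_i$, and over $W_i$ after $g_i$. Finally, apply the circulation $-\sum_i y_i$. The flows sum to zero, so the result lies in $H_s$.

Follow an item whose initial value of $\lambda_U$ is $V$. Its slots keep their colors. By (3), it is located in $V\cup U_i$ while $y_i$ is applied, and in $V\cup W_i$ while $g_i$ is applied. The flows and charges vanish near the extra sets $U_i$ and $W_i$, respectively. Since each $\phi_i$ moves locations only a bounded distance, every operation on the item depends only on $s$ within a bounded distance of $V$. The final reference coloring is admissible, so $\lambda_W$ is preserved. The family is therefore local.

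By Schreier's lemma, the stabilizer $G$ of $\Sigma$ is generated by the values at $0$ of $(\Sigma,\rho)$-local families over bounded sets containing $U$.

**Step 4: stabilizing the colors.** Let $G_i\le G$ preserve $\lambda_U$ on slots of depth at most $i$. We show that $G_i$ is generated by the values at $0$ of local families over bounded sets that stabilize $\Sigma$ and preserve these colors *for every charge*. Step 3 gives the case $i=0$.

Assume the assertion for $i-1$. Sort each generating family at depth $i$ by Step 2. Let $J$ be generated by the values $g$ at $0$ of the sorted families.

Call a *letter* the value at $0$ of a pure local family inducing a $3$-cycle at depth $i$. Here we fix bounds on the set and the radius that are large enough for the sorting just performed and for every choice of five slots. Then $J$ and the letters generate $G_{i-1}$.

A *basic relator* is an element acting trivially on slots of depth $i$ that is either a product of at most six letters, or has the form $t'^{-1}t^g$ for letters $t,t'$ and a sorted generator $g$. Let $Q_n$ be generated by the conjugates $z^u$, where $z$ is a basic relator and $u$ is a word of at most $n$ letters.

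*Claim: $Q_n=Q_{n-1}$ for all $n$ above a bounded $n_0$.*

Let $u$ have length $n$. We may replace one letter by another with the same action at depth $i$. We may likewise replace two adjacent letters by at most two. Each move multiplies $u$ on the right by an element of $Q_{n-1}$, and so does not affect whether $z^u\in Q_{n-1}$. In particular, any subsequence can be moved to the end by conjugating the letters it passes.

If two $3$-cycles have the same support, we can shorten the word. Otherwise, the sunflower lemma gives many supports whose pairwise intersections all equal one core. Move these letters to the end.

If the core is nonempty, replace consecutive pairs $tt'$ by $t'$ followed by a letter acting as $t^{t'}$. Each new support loses one core element. At least half of the new supports form a sunflower with a smaller core.

After at most two repetitions, we may assume that the word ends in $\rho+1$ disjoint $3$-cycles. Replace these by letters $t_0,\dots,t_\rho$ that are pure for disjoint sets $F_0,\dots,F_\rho$.

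Write the word as $u_0t_0\cdots t_\rho$. For $E\subseteq\{0,\dots,\rho\}$, put
$$f(E)=z^{\,u_0\prod_{e\in E}t_e}.$$
Each $f(E)$ preserves every set of items having prescribed slots of depth $i$. Such items have at most $\rho$ of these slots, so they avoid some $F_e$. On that set of items, $f(E)$ is independent of whether $e\in E$.

Take differences $f(E\cup\{e\})f(E)^{-1}$ successively in all $\rho+1$ directions. The result is the identity, and $f(\{0,\dots,\rho\})$ occurs in it exactly once. All other factors lie in $Q_{n-1}$. This proves the claim.

Let $Q$ be generated by the $J$-conjugates of $Q_{n_0}$. For $j\in J$ and a letter $t$, the relators of the second kind give $jtj^{-1}\in t'Q$ for some letter $t'$. Letters normalize $Q_{n_0}$ by the claim, so they also normalize $Q$. Hence
$$G_{i-1}=Q\,\langle\text{letters}\rangle\,J.$$

A direct product of alternating groups is presented by its $3$-cycles and their relations of length at most six. This follows from Carmichael's presentation $x_l^3=(x_lx_{l'})^2=1$, for $l\ne l'$, on the generators $x_l=(1\,2\,l)$. Thus a product of letters acting trivially at depth $i$ lies in $Q_{n_0}$.

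The even color-preserving permutations of a rack are generated by products of two color-preserving transpositions. Each such product is induced by at most two letters. It follows that $G_i$ is generated by these short products, the sorted generators, and the elements $z^u$ with $|u|\le n_0$.

All of them come from bounded products of local families. Each letter induces the same $3$-cycle for all charges in its family. So does $t^g$, because the three slots are located in the set over which the product is taken. The color conditions therefore hold for every charge.

**Step 5: removing the auxiliary locations.** Consider a generating family $(g_s)$ for $G_\rho$, over a bounded set $W\supseteq U$ and of radius $r$. By (3), all its members preserve $\lambda_U$ on items of depth at most $\rho$.

Let $s$ vanish on a sufficiently large bounded neighborhood of $U$. Let $y$ move each charge $s_v$ to the first location at or after $v$ outside $W^r$. This flow fixes $\Sigma$. The elements
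$$y\,g_{s+\partial y}\,y^{-1}$$
form a $(\Sigma,\rho)$-local family over $U$, of bounded radius, with value $g_0$ at $0$.

Products of these families have the same radius. Since $h\in G_\rho$, some product agrees with $h$ at charge $0$ on all items of depth at most $\rho$. Replacing its member at $0$ by $h$ completes the proof. ∎
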